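\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Boundedness of singularities and Behrend function]{Boundedness of singularities, Behrend function and Hilbert scheme of points on $\C^3$}
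\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singularities of $\Hilb^n(\C^3)$ are bounded in each embedding dimension, uniformly in $n$. Up to smooth factors, every singularity of embedding dimension at most $e$ which occurs for some $n$ already occurs for one fixed $n=n(e)$. The same holds for the trace potential. Hence the Behrend function and the order of the local monodromy are bounded in terms of the number of variables on which the potential depends. No simple singularity other than a Morse point occurs. We also show that, over all $n$, only finitely many elementary components have generic Behrend value or multiplicity below a given bound.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. The Hilbert scheme $X_n=\Hilb^n(\C^3)$ is the moduli space of degree zero Donaldson--Thomas theory. It is the critical locus of the potential
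\[
 f_n=\Tr(A[B,C])
\]
on the smooth variety of triples of $n\times n$ matrices with a cyclic vector, taken up to conjugation. For $P\in X_n$ let $F_P$ be the Milnor fiber of $f_n$ and $T_P$ its monodromy. By \cite{B}, the Behrend function is
\begin{equation}\label{eq:behrend}
 \nu_{X_n}(P)=(-1)^n\bigl(1-\chi(F_P)\bigr).
\end{equation}

Behrend--Fantechi \cite{BF} found the value $(-1)^n$ at monomial ideals. Jelisiejew--Kool--Schmiermann \cite{JKS} proved that $\nu_{X_n}$ is not constant. Jiang \cite{J} used the local monodromy to find the values $2$ on $X_9$ and $3$ on $X_{12}$, and asked for a bound on the power of $T_P$ which is unipotent, for fixed $n$.

The question behind this work is which singularities occur on $X_n$. Many moduli spaces satisfy Vakil's Murphy's law \cite{V}: up to smooth factors they have every singularity defined over $\mathbb Z$. Jelisiejew \cite{Je2} proved such a law, up to retraction, for points in $\mathbb A^{16}$. The singularities of $X_n$ must be critical loci, and one might expect this to be the only restriction. Local models are known for small $n$ and for special classes of ideals, see \cite{DS}, \cite{Hu}, \cite{JRS}. Iarrobino \cite{I} proved that $X_n$ is reducible for large $n$. The large families which prove reducibility have been observed to have still larger tangent spaces, see \cite{GGGL}, \cite{Je3}, \cite{S}.

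In this paper we show that the critical loci which occur are severely restricted. In each embedding dimension they form a bounded family, although $n$ is arbitrary.

\subsection{Main result}
A germ $Y$ of an analytic space \emph{occurs} at $P\in X_n$ if
\[
 Y\times(\C^a,0)\simeq (X_n,P)\times(\C^b,0)\qquad\text{for some }a,b.
\]
Two function germs are \emph{stably equivalent} if they differ by a change of coordinates after we add to each a quadratic form, possibly degenerate, in new variables. A function germ $g$ \emph{occurs} at $P$ if it is stably equivalent to the germ of $f_n$ at $P$.

\begin{theorem}\label{thm:main}
For every $e\ge0$ there is an integer $n(e)$ with the following properties.
\begin{enumerate}
\item A germ of embedding dimension at most $e$ which occurs on some $X_n$ occurs on $X_{n(e)}$.
\item A function germ in at most $e$ variables which occurs on some $X_n$ occurs on $X_{n(e)}$.
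\end{enumerate}
Moreover, no singular germ of embedding dimension at most $2$ occurs on any $X_n$.
\end{theorem}

Thus the simple singularities $A_k$ $(k\ge2)$, $D_k$, $E_6$, $E_7$, $E_8$ never occur as the potential. The theorem also gives a bound of the kind asked for in \cite{J}, which does not depend on $n$.

\begin{corollary}\label{cor:monodromy}
For every $e$ there are positive integers $R(e)$ and $m(e)$ such that, whenever a function of at most $e$ variables occurs at a point $P$ of any $X_n$,
\[
 |\nu_{X_n}(P)|\le\dim\widetilde H^*(F_P,\Q)\le R(e),
 \qquad T_P^{\,m(e)}\text{ is unipotent}.
\]
In particular, the isolated singularities in $e$ variables which occur have bounded Milnor number.
\end{corollary}

For an irreducible component $\Gamma$ of $X_n$, let $\nu_\Gamma$ be the generic value of the Behrend function. The multiplicity of $\Gamma$ is the length of the local ring of $X_n$ at its generic point. The component is \emph{elementary} if its members are supported at one point. There are infinitely many elementary components, since $\dim X_n$ grows faster than linearly \cite{I}. For an ideal $I$ supported at one point, with maximal ideal $\mathfrak m$, its \emph{order} is the largest $o$ with $I\subset\mathfrak m^o$.

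\begin{theorem}\label{thm:components}
\leavevmode
\begin{enumerate}
\item For every $R$, only finitely many elementary components of $\bigsqcup_nX_n$ have $|\nu_\Gamma|\le R$, and only finitely many have multiplicity at most $R$.
\item If the general member of an elementary component $\Gamma$ has order $o$ and socle dimension $s$, then
\[
 |\nu_\Gamma|\ge 2^{\,o+\binom{s+1}{2}-3}.
\]
\end{enumerate}
\end{theorem}

Both theorems come from the following statement. A family can fill all but $e$ directions of the tangent space only if all but boundedly many of its points are reduced.

\begin{theorem}\label{thm:families}
For every $e\ge0$ there is an integer $n(e)$ with the following property. Let $\Sigma\subset X_n$ be a locally closed complex submanifold with
\[
 \dim T_PX_n\le\dim\Sigma+e\qquad\text{for all }P\in\Sigma.
\]
Then for a dense set of $P\in\Sigma$, the subscheme $Z_P$ is a disjoint union of reduced points and a scheme of length at most $n(e)$. If $e\le2$, these $P$ are smooth points of $X_n$ and lie on the smoothable component.
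\end{theorem}

The proof regards a module over $\C[x,y,z]$ as an arc, with parameter $z$, in a variety of matrix presentations. The center of the arc records the kernel and cokernel of $z$. Two dimension counts bound their length, and a gradient inequality then bounds $n$. Comparing a family of arcs with the Nash tangent bundle is the idea behind Mather discrepancies \cite{dFEI}. Counting commuting nilpotent pairs by Jordan type is standard, see \cite{Ba}.

\begin{remark}
The bound on the length of the plane section is explicit and polynomial in $e$. The number $n(e)$ also depends on resolutions of singularities, and we do not estimate it.
\end{remark}

\subsection{Convention}
Let $\cC_n\subset\Mat_n^3$ be the scheme of commuting triples. It is the critical locus of $\Tr(A[B,C])$. A triple is a $\C[x,y,z]$-module structure on $\C^n$. The germ of $f_n$ at $P$ and the germ of the trace function at a corresponding triple differ only by dummy variables, see \cite[Proposition 3.1]{J}. Passing from $X_n$ to $\cC_n$ adds $n^2-n$ both to the dimension of a family and to the dimension of a tangent space.

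We use one classical fact, see \cite{F}, \cite{K}, \cite{CN}.
\begin{itemize}
\item[$(*)$] If $Z\subset\C^3$ is supported at one point and has order $1$ or socle dimension $1$, then $Z$ is smoothable and $X_n$ is smooth of dimension $3n$ at $Z$.
\end{itemize}

\subsection{Outline}
In \S\ref{sec:arcs} we study presentations and their arcs. In \S\ref{sec:local} we bound the local invariants of a family supported at one point. Theorem~\ref{thm:families} is proved in \S\ref{sec:families}, and the other results in \S\ref{sec:main}. In \S\ref{sec:examples} we give examples which show the limits of the theorems.

\section{Presentations and arcs}\label{sec:arcs}

\subsection{The scheme of presentations}
Let $\cP_r\subset\Mat_r^6$ be the scheme of tuples $(\Phi,A_0,A_1,B_0,B_1,\xi)$ with
\begin{equation}\label{eq:P}
 A_0\Phi=\Phi A_1,\quad B_0\Phi=\Phi B_1,\quad
 [A_0,B_0]=\Phi\xi,\quad [A_1,B_1]=\xi\Phi.
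\end{equation}
Put $\delta=\det\Phi$. The open subscheme $\{\delta\ne0\}$ is isomorphic to $\GL_r\times\Mat_r^2$ through $(\Phi,A_0,B_0)$. So it is smooth of dimension $3r^2$. Let $\cV_r$ be its closure.

At a point of $\cP_r$, the pair $(A_0,B_0)$ makes $\coker\Phi$ a $\C[x,y]$-module, and $(A_1,B_1)$ does the same for $\ker\Phi$. The following \emph{moves} preserve \eqref{eq:P} and the isomorphism classes of these two modules. For $g_0,g_1\in\GL_r$, the first is
\[
 \Phi\mapsto g_0\Phi g_1^{-1},\quad A_i\mapsto g_iA_ig_i^{-1},\quad
 B_i\mapsto g_iB_ig_i^{-1},\quad \xi\mapsto g_1\xi g_0^{-1}.
\]
For $\alpha,\beta\in\Mat_r$, the second fixes $\Phi$ and is
\begin{gather*}
 (A_0,A_1,B_0,B_1)\mapsto(A_0+\Phi\alpha,\ A_1+\alpha\Phi,\ B_0+\Phi\beta,\ B_1+\beta\Phi),\\
 \xi\mapsto\xi+A_1\beta-\beta A_0+\alpha B_0-B_1\alpha+\alpha\Phi\beta-\beta\Phi\alpha.
\end{gather*}

\begin{lemma}\label{lem:stratum}
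Let $\cS\subset\Mat_N^2\times\Mat_N^2$ be a constructible set of pairs of commuting pairs, stable under $\GL_N\times\GL_N$. The points of $\cP_r$ where $\Phi$ has corank $N$ and $(\coker\Phi,\ker\Phi)\in\cS$ form a set of dimension at most
\[
 3r^2-2N^2+\dim\cS .
\]
\end{lemma}
\begin{proof}
Matrices of corank $N$ form an orbit of dimension $r^2-N^2$. Fix $\Phi=\operatorname{diag}(1_{r-N},0)$. The first equation in \eqref{eq:P} says that
\[
 A_0=\begin{pmatrix}a&*\\0&A'\end{pmatrix},\qquad
 A_1=\begin{pmatrix}a&0\\ *&A''\end{pmatrix}.
\]
Apart from $A',A''$, these have $r^2-N^2$ free entries. The same holds for $B_0,B_1$. The corner blocks $((A',B'),(A'',B''))$ lie in $\cS$. The last two equations determine $\xi$ outside its lower right $N\times N$ block. The total is at most $3(r^2-N^2)+\dim\cS+N^2$.
\end{proof}

\subsection{The arc of a commuting triple}
Let $\gamma$ be a point of $\cP_r$ with values in $\C[z]$ or $\C[[z]]$, with $\delta(\gamma)\ne0$. Let $\Lambda_\gamma$ be the module of solutions, over the same ring, of the equations \eqref{eq:P} linearized at $\gamma$. It is the kernel of a map of free modules, and its generic fiber is a tangent space of $\{\delta\ne0\}$. Hence it is a direct summand of rank $3r^2$ in a free module of rank $6r^2$. In particular, the values of its elements at $z=0$ form a vector space $\Lambda_\gamma(0)$ of dimension $3r^2$.

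A commuting triple $w=(A,B,C)\in\cC_n$ gives the point
\[
 \gamma_w=(z-C,\ A,\ A,\ B,\ B,\ 0)\in\cP_n(\C[z]).
\]

\begin{lemma}\label{lem:division}
Every element of $\Lambda_{\gamma_w}$ is the sum of infinitesimal moves with coefficients in $\C[z]$ and a vector $(-\dot C,\dot A,\dot A,\dot B,\dot B,0)$ with $(\dot A,\dot B,\dot C)\in T_w\cC_n$.
\end{lemma}
\begin{proof}
Since $\Phi=z-C$ is monic, every polynomial matrix has the form $\Phi g+\text{constant}$. Infinitesimal moves with $g_0=1$ change $\dot\Phi$, $\dot A_0$, $\dot B_0$ independently by arbitrary matrices of the form $\Phi g$. So we may assume that $\dot\Phi=-\dot C$, $\dot A_0=\dot A$ and $\dot B_0=\dot B$ are constant. The first three linearized equations become
\begin{gather*}
 \Phi(\dot A_1-\dot A)=-[\dot A,C]-[A,\dot C],\qquad
 \Phi(\dot B_1-\dot B)=-[\dot B,C]-[B,\dot C],\\
 \Phi\dot\xi=[\dot A,B]+[A,\dot B].
\end{gather*}
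The right sides are constant, while a nonzero matrix $\Phi g$ has positive degree. Hence both sides of each equation vanish.
\end{proof}

\subsection{A gradient inequality}
The next lemma is a form of the \L ojasiewicz inequality for $\delta$ on $\cV_r$.

\begin{lemma}\label{lem:gradient}
For every $r\ge1$ there is an integer $K_r\geq1$ with the following property. Let $\gamma\in\cP_r(\C[[z]])$ have $\ord\delta(\gamma)=n<\infty$, and write $d\delta(\Lambda_\gamma)=z^k\C[[z]]$. Then $n-k\ge n/K_r$.
\end{lemma}
\begin{proof}
The form $d\delta$ vanishes nowhere on $\{\delta\ne0\}$. Take the Nash blow-up of $\cV_r$ and then a log resolution. We obtain a proper map $\widetilde\cV\to\cV_r$ from a smooth variety, which is an isomorphism over $\{\delta\ne0\}$, with these properties:
\begin{itemize}
\item the tangent bundle of $\{\delta\ne0\}$ extends to a subbundle $\mathcal T$ of $\widetilde\cV\times\Mat_r^6$;
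\item $\delta$ has divisor $\sum m_iD_i$ with all $m_i>0$, and $d\delta(\mathcal T)=\mathcal O(-\sum a_iD_i)$.
\end{itemize}
The arc $\gamma$ lies in $\cV_r$ and lifts to $\widetilde\cV$. The pullback of $\mathcal T$ is $\Lambda_\gamma$, since both are direct summands with the same generic fiber. If the lift meets $D_i$ with order $l_i$, then
\[
 n=\sum m_il_i,\qquad k=\sum a_il_i.
\]
Apply this to an arc $\eta$ whose lift is transverse to $D_i$ at a general point. Its derivative $\eta'$ lies in $\Lambda_\eta$, and $d\delta(\eta')=(\delta\circ\eta)'$ has order $m_i-1$. Thus $a_i\le m_i-1$. For $\gamma$ we get $n-k\ge\sum l_i\ge n/\max_i m_i$.
\end{proof}

\section{The local invariants of a punctual family}\label{sec:local}

Let $\cF\subset\cC_n$ be an irreducible locally closed subvariety consisting of nilpotent triples. For $w\in\cF$ let $M$ be the corresponding module, and put
\[
 M_0=M/zM,\qquad M_1=\ker(z\colon M\to M).
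\]
These are $\C[x,y]$-modules of the same length $N$. Let $\lambda$ and $\mu$ be the Jordan types of $x$ on $M_0$ and $M_1$, with $b_0$ and $b_1$ parts respectively. Let $s$ be the socle dimension of $M$, which is also that of $M_1$. The \emph{defect} of $\cF$ is
\[
 d=\dim T_w\cC_n-\dim\cF .
\]
We replace $\cF$ by a smooth dense open subset on which all these invariants are constant.

\begin{theorem}\label{thm:punctual}
We have
\[
 d\ge b_0+b_1+\binom s2,\qquad N\le d^4,\qquad n\le K_N\,d.
\]
In particular $n\le n_0(d):=d\cdot\max_{N\le d^4}K_N$.
\end{theorem}

The proof occupies the next three subsections. Let $\cS\subset\Mat_N^2\times\Mat_N^2$ be the constructible set of all matrix representatives of $(M_0,M_1)$, for $w\in\cF$.

\subsection{Two bounds for the set of centers}

\begin{proposition}\label{prop:lower}
$\dim\cS\ge2N^2-d$.
\end{proposition}
\begin{proof}
Consider the morphism
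\[
 \GL_n^2\times\Mat_n^2\times\cF\longrightarrow\cP_n\subset\Mat_n^6
\]
which applies the two moves to $\gamma_w(0)$. At $(1,0,w)$ the image of its differential is spanned by the infinitesimal moves and the image of $T_w\cF$. If $T_w\cF$ is replaced by $T_w\cC_n$, this span becomes $\Lambda_{\gamma_w}(0)$, by Lemma~\ref{lem:division}. So the differential has rank at least $3n^2-d$. The image of the morphism therefore has at least this dimension. By Lemma~\ref{lem:stratum} its dimension is at most $3n^2-2N^2+\dim\cS$.
\end{proof}

Let $\cN_\mu$ be the variety of commuting nilpotent pairs $(A',B')$ in $\Mat_N$ with $A'$ of Jordan type $\mu$. Let $\cN_{\mu,s}\subset\cN_\mu$ be the locus where $\dim(\ker A'\cap\ker B')\ge s$.

\begin{lemma}\label{lem:pairs}
If $\mu$ has $b$ parts, then $\cN_\mu$ is irreducible of dimension $N^2-b$, and $\cN_{\mu,s}$ has codimension at least $\binom s2$ in it.
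\end{lemma}
\begin{proof}
Fix $A'$. Restriction to $\ker A'$ maps the centralizer of $A'$ onto the parabolic subalgebra $\mathfrak p\subset\mathfrak{gl}_b$ which preserves the subspaces $\ker A'\cap\operatorname{im}A'^j$. An element of the centralizer is nilpotent if and only if its restriction is, since a nonzero $A'$-stable subspace meets $\ker A'$.

The nilpotent elements of $\mathfrak p$ form an irreducible variety of codimension $b$. This proves the first claim.

Let $\mathfrak b\subset\mathfrak p$ be a Borel subalgebra with nilradical $\mathfrak u$. The nilpotent variety of $\mathfrak p$ has dimension $\dim(\mathfrak p/\mathfrak b)+\dim\mathfrak u$. It is swept out by the conjugates of $\mathfrak u$, which form a family of dimension $\dim(\mathfrak p/\mathfrak b)$. The elements of $\mathfrak u$ of Jordan type $\rho$ have codimension $\sum(i-1)\rho_i$ in $\mathfrak u$, see \cite{Sp}. This is at least $\binom s2$ if $\rho$ has at least $s$ parts.
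\end{proof}

Since $\cS\subset\cN_\lambda\times\cN_{\mu,s}$, these two results give the first inequality of Theorem~\ref{thm:punctual}. If $M=\C[x,y,z]/I$ has order $o$, then $b_0=\dim M/(x,z)M\ge o$. Also $b_1\ge s$. So in this case
\begin{equation}\label{eq:ordersocle}
 d\ge o+\binom{s+1}{2}.
\end{equation}

\subsection{The length of the plane section}
The modules $M_0$ and $M_1$ lie on a common plane curve. If $N$ is large, this imposes many further conditions on $\cS$. We count them by moving $M_0$ while keeping $M_1$ fixed.

Put $\mu_{b_1+1}=0$, and choose $i\le b_1$ with $\kappa=\mu_i-\mu_{i+1}$ maximal. Let $t=\lceil\kappa/b_0\rceil-1$, and let $\Pi$ be the space of polynomials $p=p_1x+\dots+p_tx^t$.

\begin{lemma}\label{lem:shear}
The map
\[
 \cS\times\Pi\longrightarrow\cN_\lambda\times\cN_\mu,\qquad
 \bigl((A',B'),M_1,p\bigr)\longmapsto\bigl((A',B'+p(A')),M_1\bigr)
\]
has finite fibers.
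\end{lemma}
\begin{proof}
Fix a point $(\widetilde M_0,M_1)$ of the target. A point of the fiber is determined by $p$. Choose $b_0$ generators of $\widetilde M_0$ over $\C[[x]]$, and a matrix $H$ over $\C[[x]]$ which expresses the action of $y$ on them. Put $h(x,y)=\det(y-H)$. It is monic of degree $b_0$ in $y$.

Suppose $p$ occurs in the fiber, and let $M$ be a corresponding member of $\cF$. Then $H-p$ expresses the action of $y$ on $M/zM$. Lift the generators to $M$. They generate $M$ over $\C[[x,z]]$, and $y$ acts on them by a matrix of the form $H-p+zH'$. By the Cayley--Hamilton theorem, $\det(y+p-H-zH')$ annihilates $M$. Therefore
\begin{equation}\label{eq:kills}
 h(x,y+p(x))\,M_1=0.
\end{equation}

The subquotient $x^{\mu_{i+1}}M_1/x^{\mu_i}M_1$ is free of rank $i$ over $\C[x]/(x^\kappa)$. Lift the action of $y$ on it to a matrix $H_1$ over $\C[[x]]$, and put
\[
 G(u)=\det h(x,H_1+u)\in\C[[x]][u].
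\]
This polynomial is monic of degree $ib_0$ and does not depend on $p$. By \eqref{eq:kills}, all entries of $h(x,H_1+p)$ are divisible by $x^\kappa$. Hence $\ord_xG(p)\ge i\kappa$. So one of the $ib_0$ Puiseux roots $\rho$ of $G$ satisfies
\[
 \ord_x(p-\rho)\ge\kappa/b_0>t.
\]
Each root satisfies this for at most one $p\in\Pi$.
\end{proof}

Lemma~\ref{lem:shear} gives $\dim\cS+t\le2N^2-b_0-b_1$. With Proposition~\ref{prop:lower} we get $b_0+b_1+t\le d$. Thus $b_0,b_1\le d$ and $\kappa\le b_0(t+1)\le d^2$. Finally
\[
 N=\sum_{j=1}^{b_1}j(\mu_j-\mu_{j+1})\le\kappa\,b_1^2\le d^4.
\]
This is the second inequality of Theorem~\ref{thm:punctual}.

\subsection{The length of the module}
Fix $w=(A,B,C)\in\cF$. The module $M$ has $N$ generators over $\C[[z]]$, so it is the cokernel of an $N\times N$ matrix $\Phi$ over $\C[[z]]$. Lifting the actions of $x$ and $y$ gives an arc $\gamma\in\cP_N(\C[[z]])$ with $\ord\delta(\gamma)=n$. Write $d\delta(\Lambda_\gamma)=z^k\C[[z]]$.

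Let $v\in\Lambda_\gamma$ and $\epsilon^2=0$. Then $\gamma+\epsilon v$ satisfies \eqref{eq:P}. The cokernel of $\Phi+\epsilon\dot\Phi$ is flat over $\C[\epsilon]$, because $\Phi$ is injective, and it has commuting actions of $x,y,z$. A choice of basis gives a tangent vector $(\dot A,\dot B,\dot C)\in T_w\cC_n$. The matrix $z-C-\epsilon\dot C$ presents the same $\C[[z]][\epsilon]$-module. Comparing Fitting ideals, we find a unit $u_0+\epsilon u_1$ with
\[
 \det(z-C-\epsilon\dot C)=(u_0+\epsilon u_1)\bigl(\delta(\gamma)+\epsilon\,d\delta(v)\bigr).
\]
Here $u_0=z^n/\delta(\gamma)$ does not depend on $v$. So the variation of the characteristic polynomial of $C$ is congruent to $u_0\,d\delta(v)$ modulo $z^n$.

It follows that the differential of the characteristic polynomial has rank at least $n-k$ on $T_w\cC_n$. It vanishes on $T_w\cF$, since $C$ is nilpotent throughout $\cF$. Hence $n-k\le d$, and Lemma~\ref{lem:gradient} gives $n\le K_Nd$. This completes the proof of Theorem~\ref{thm:punctual}.\qed

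\subsection{Small defect}

\begin{proposition}\label{prop:small}
Suppose that the members of $\cF$ are cyclic modules and $d\le5$. Then the general member has order $1$ or socle dimension $1$.
\end{proposition}
\begin{proof}
Suppose that $o\ge2$ and $s\ge2$ on $\cF$. The first inequality of Theorem~\ref{thm:punctual} forces $b_0=b_1=s=2$ and $d=5$.

The locus $\cN_{\mu,2}$ is defined by $B'|_{\ker A'}=0$, and is irreducible. By the proof of Lemma~\ref{lem:pairs}, its codimension in $\cN_\mu$ is $2$ if $\mu_1=\mu_2$ and $1$ otherwise. By Proposition~\ref{prop:lower} we must have $\mu_1>\mu_2$, and $\cS$ is dense in $\cN_\lambda\times\cN_{\mu,2}$.

For $M=\C[x,y,z]/I$ we have $M_0=\C[x,y]/J$, where $J$ is the image of $I$. The ideal $J$ annihilates $M_1$. By density, for general $M_0\in\cN_\lambda$ the ideal $J$ annihilates every module in $\cN_{\mu,2}$. These include the pairs $(A',cA')$ with $A'$ of type $\mu$ and $c\in\C$.

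We have $J\subset(x,y)^2$. Since $b_0=2$, some element of $J$ has a nonzero quadratic part $q$. It acts on $(A',cA')$ as $q(1,c)A'^2$ plus higher powers of $A'$. Thus $A'^2=0$. It follows that $\mu=(2,1)$, $N=3$, $\lambda=(2,1)$ and $J=(x,y)^2$. Then $B'^2=0$ on all of $\cN_{(2,1)}$. This is false for the pair $(B'^2,B')$ with $B'$ a Jordan block of size $3$.
\end{proof}

\section{The proof of Theorem \ref{thm:families}}\label{sec:families}

Put $n(e)=(e+1)\,n_0(e+3)$. Take any nonempty open subset of $\Sigma$. Shrink it first so that the number of support points of $Z_P$ is maximal, and then so that $\dim T_PX_n$ is minimal. Both conditions are open. Fix a point $P$ of the resulting set, and write
\[
 Z_P=Z_1\sqcup\dots\sqcup Z_l,
\]
where $Z_i$ is supported at one point and has length $n_i$. Let $t_i$ be the tangent dimension of $X_{n_i}$ at $Z_i$.

Near $P$ there is an analytic isomorphism $X_n\simeq\prod X_{n_i}$. Along $\Sigma$ each factor stays supported at one point. Its tangent dimension stays equal to $t_i$, because these dimensions are upper semicontinuous and their sum is constant.

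Let $\Gamma_i\subset X_{n_i}$ be the locally closed set of schemes which are supported at one point and have tangent dimension $t_i$. Then $\Sigma\subset\prod\Gamma_i$ near $P$. Choose an irreducible component $\Gamma_i'$ of $\Gamma_i$ through $Z_i$ of maximal dimension. The numbers $e_i=t_i-\dim\Gamma'_i$ are nonnegative, and
\[
 \sum_i e_i\le\dim T_PX_n-\dim\Sigma\le e.
\]
The set $\Gamma'_i$ is stable under translations. Its members supported at the origin give a family in $\cC_{n_i}$ of defect $e_i+3$. By Theorem~\ref{thm:punctual},
\[
 n_i\le n_0(e+3).
\]

Suppose that $e_i\le2$. By Proposition~\ref{prop:small} and $(*)$, the set $\Gamma_i'$ lies in the smoothable component and $t_i=3n_i$. So $Z_i$ is smoothable and is a smooth point of $X_{n_i}$. This proves the assertion for $e\le2$.

If $e_i=0$, then $\Gamma'_i$ has dimension $3n_i$ and is dense in the smoothable component. This forces $n_i=1$. Hence at most $e$ of the $Z_i$ are nonreduced, and their total length is at most $n(e)$.\qed

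\section{The proof of Theorems \ref{thm:main} and \ref{thm:components}}\label{sec:main}

\subsection{Removing reduced points}
We include the proof of a standard factorization property.

\begin{lemma}\label{lem:split}
If $Z=Z'\sqcup Z''$, with lengths $n=n'+n''$, then $f_n$ at $Z$ is stably equivalent to $f_{n'}+f_{n''}$ at $(Z',Z'')$. In particular, adding or removing reduced points does not change the stable equivalence class of the potential.
\end{lemma}
\begin{proof}
The group $\operatorname{SL}_3$ preserves the potential, so we may assume that $z$ separates the points of $Z$. Write $\Mat_n=\mathfrak l\oplus\mathfrak q$ for the block diagonal and off-diagonal matrices. The triple of $Z$ lies in $\mathfrak l^3$, and $\operatorname{ad}C$ is invertible on $\mathfrak q$ for all nearby $C\in\mathfrak l$.

Conjugation by $\exp\mathfrak q$ identifies $\Mat_n^3$ locally with $\mathfrak q\times\Mat_n^2\times\mathfrak l$. The potential does not depend on the first factor. For $C\in\mathfrak l$ it equals
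\[
 \Tr(A_{\mathfrak l}[B_{\mathfrak l},C])+\Tr([C,A_{\mathfrak q}]B_{\mathfrak q}).
\]
The first term is $f_{n'}+f_{n''}$. The second is a quadratic form in the coordinates $[C,A_{\mathfrak q}]$ and $B_{\mathfrak q}$. The last assertion follows from $f_1=0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
Suppose that
\[
 Y\times(\C^a,0)\simeq(X_n,P)\times(\C^b,0),
\]
where $Y$ has embedding dimension at most $e$. Project $\{0\}\times\C^a$ to $X_n$. Near a point of maximal rank, the image is a submanifold $\Sigma$ of dimension at least $a-b$. At every point of $\Sigma$ the germ $Y$ occurs, and the tangent space of $X_n$ has dimension at most $e+a-b$.

By Theorem~\ref{thm:families}, some point of $\Sigma$ is a union of reduced points and a scheme of length at most $n(e)$. Add or remove reduced points until the length is $n(e)$. This changes the germ of the Hilbert scheme only by a smooth factor, which proves (1). If $e\le2$, the same point of $\Sigma$ is a smooth point of $X_n$, so $Y$ is smooth.

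For (2), suppose that a change of coordinates identifies $g+q_1$ with $f_n+q_2$, where $q_1,q_2$ are quadratic forms. On critical loci it gives an isomorphism as above, with
\[
 Y=\Crit(g),\qquad \C^a=\ker q_1,\qquad \C^b=\ker q_2.
\]
The germ of $g+q_1$ is the same at all points of $\{0\}\times\ker q_1$. So $g$ occurs at every point of $\Sigma$. Now argue as before, using Lemma~\ref{lem:split}.\qed

\subsection{The proof of Corollary \ref{cor:monodromy}}
The vanishing cycle complex of $f_{n(e)}$ is constructible. So the graded spaces $\widetilde H^*(F_Q,\Q)$, $Q\in X_{n(e)}$, with their monodromy, fall into finitely many isomorphism classes. Each monodromy is quasi-unipotent.

A dummy variable does not change this cohomology. Adding a square shifts its degree by one and multiplies the monodromy by $-1$, by the Sebastiani--Thom theorem \cite{M}. Theorem~\ref{thm:main}(2) therefore gives $R(e)$ and an even integer $m(e)$ as required. The bound on $\nu_{X_n}$ follows from \eqref{eq:behrend}. For an isolated singularity, $\dim\widetilde H^*$ is the Milnor number.\qed

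\subsection{The proof of Theorem \ref{thm:components}}
Let $P$ be a general point of a component $\Gamma$, and put
\[
 e_\Gamma=\dim T_PX_n-\dim\Gamma.
\]
The local ring at the generic point of $\Gamma$ has embedding dimension $e_\Gamma$. So the multiplicity of $\Gamma$ is at least $e_\Gamma+1$.

Near $P$, the component $\Gamma$ is a stratum of a Whitney stratification of $f_n^{-1}(0)$ satisfying Thom's condition. Hence the restriction $g$ of $f_n$ to a transverse slice has an isolated critical point, and its Milnor fiber is homotopy equivalent to $F_P$. By \eqref{eq:behrend}, $|\nu_\Gamma|$ is the Milnor number of $g$.

The Hessian of $f_n$ has kernel $T_PX_n\supset T_P\Gamma$, so $g$ has corank $e_\Gamma$. After splitting off squares, its Jacobian ideal is a complete intersection of $e_\Gamma$ equations of order at least two. Therefore
\begin{equation}\label{eq:two}
 |\nu_\Gamma|\ge2^{e_\Gamma}.
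\end{equation}

So a bound on $|\nu_\Gamma|$ or on the multiplicity bounds $e_\Gamma$. If $\Gamma$ is elementary, Theorem~\ref{thm:families} then bounds $n$. Each $X_n$ has finitely many components, which proves (1). The members of an elementary component supported at the origin form a family of defect $e_\Gamma+3$. So (2) follows from \eqref{eq:ordersocle} and \eqref{eq:two}.\qed

\section{Examples}\label{sec:examples}

\subsection{The Pfaffian}
At $\mathfrak m^2\in X_4$ the Pfaffian of a generic skew $6\times6$ matrix occurs \cite{DS}. It has $15$ variables, and its critical locus is the cone over the Grassmannian $\operatorname{Gr}(2,6)$. So the least embedding dimension of a singular germ which occurs lies between $3$ and $15$. We do not know its value.

\subsection{Curves on threefolds}
Boundedness does not hold for Donaldson--Thomas moduli spaces in general. A $(0,-2)$-curve of width $k$ on a Calabi--Yau threefold has deformation space $\Crit(t^{k+1})$, and every $k\ge2$ appears \cite{R}. By Theorem~\ref{thm:main}, none of these germs occurs on any $X_n$. By Corollary~\ref{cor:monodromy}, only finitely many of the functions $u^a+v^b+w^c$ with $a,b,c\ge2$ can occur.

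\subsection{Points on $\C^4$}
The Hilbert schemes of points on $\C^4$ have infinitely many generically smooth elementary components \cite{Je1}. On each of them the generic Behrend value is $\pm1$. Thus Theorem~\ref{thm:components}(1) fails for $\C^4$, and so does Theorem~\ref{thm:families}, already for $e=0$.

\end{document}
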